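\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\newcommand\bR{\mathbb{R}}
\newcommand\bC{\mathbb{C}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bH{\mathbb{H}}
\newcommand\PSL{\mathrm{PSL}}
\newcommand\hd{\operatorname{hd}}
\newcommand\Lloc{L^2_{\mathrm{loc}}}

\begin{document}

\title[]{Discrete subgroups of products: hyperbolic 3-manifolds and $\bH^2\times\bH^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fundamental group of a closed hyperbolic 3-manifold never acts properly by isometries on $\bH^2\times\bH^2$. More generally, a group without $\bZ^2$ acting freely and properly on a higher rank symmetric space of noncompact type and dimension $d$ has homological dimension at most $d-2$. We also show that a torsion-free irreducible discrete subgroup of $\PSL(2,\bR)\times\PSL(2,\bR)$ of homological dimension at least three is a lattice.
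\end{abstract}

\maketitle

\section*{Introduction}

Discrete subgroups of infinite covolume in higher rank Lie groups are far from understood, and most general results about them use property (T). Little is known in a product such as $\PSL(2,\bR)\times\PSL(2,\bR)$. Following a question of Benoist, Brody, Fisher, Mj and van Limbeek \cite{BFMvL} ask whether a discrete subgroup of a product with dense projections has to be a lattice. Connell, McReynolds and Wang \cite{CMW} bound the homological dimension of Zariski dense discrete subgroups of simple groups which are not lattices, and raise questions about the semisimple case.

Let $M$ be a closed hyperbolic 3-manifold. A test for both problems is whether $\pi_1(M)$ can act properly by isometries on $\bH^2\times\bH^2$. Coarse geometry gives no obstruction, since Brady and Farb \cite{BF} have embedded $\bH^{p+q-1}$ quasi-isometrically in $\bH^p\times\bH^q$ for all $p,q\geq2$. We show here that there is no such action, and that none of these embeddings can be made equivariant under a cocompact lattice. The main theorem is Theorem \ref{main}: on a symmetric space of noncompact type, of dimension $d$ and rank at least two, a torsion-free discrete group of isometries of homological dimension at least $d-1$ contains $\bZ^2$.

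We begin in section \ref{s:cuts} by relating homology in codimension one to the ends of a locally symmetric manifold. Section \ref{s:ends} contains the analytic part of the proof: the quotient by an irreducible discrete group has at most one end of infinite volume. Wr\'obel \cite{Wr} obtained this conclusion under property (T), and for certain subgroups of products. Recent spectral gap theorems replace (T) when the group lies in a lattice \cite{BDGG}, or when all the limits of its conjugates have dense projections \cite{BGL}. We make neither assumption, and we use no spectral gap. Our starting point is the classical splitting of the Bochner formula on a product, which underlies the rigidity of irreducible lattices (see \cite{MS,Sh}). The study of ends by harmonic functions is also classical, see for instance \cite{NR}. The new point is a local estimate, which only needs the density of the projections of the group itself.

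In section \ref{s:main} we prove the main theorem. Finally, in section \ref{s:psl}, we consider products of copies of $\PSL(2,\bR)$ and $\PSL(2,\bC)$. There we answer the question of \cite{BFMvL} for all torsion-free groups of homological dimension at least $d-1$, and we determine, up to finite index, the closed aspherical 3-manifold groups which act properly on $\bH^2\times\bH^2$. Our method only sees codimension one. It says nothing about Benoist's question for free or surface groups, about cusped 3-manifolds, or about the Brady--Farb embeddings into three or more factors.

\section{Homological dimension and ends}\label{s:cuts}

Throughout the paper, $G$ is a connected semisimple Lie group with trivial centre, without compact factors, and of real rank at least two. We denote by $X=G/K$ its symmetric space and by $d\geq4$ the dimension of $X$. The Zariski topology is the real one given by the adjoint representation. If $(G_i)_{i\in I}$ are the simple factors of $G$ and $J\subset I$, we write $G_J$ for the corresponding product, $X_J$ for its symmetric space and $p_J:G\to G_J$ for the projection. Note that $\dim X_J\leq d-2$ when $J\neq I$.

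The \emph{homological dimension} $\hd(\Gamma)$ of a group is the supremum of the $j$ such that $H_j(\Gamma;V)\neq0$ for some $\bZ\Gamma$-module $V$. We use the following standard facts \cite{Bi}. If $\Gamma$ acts freely and properly on a contractible $n$-manifold, then $\hd(\Gamma)\leq n$, with equality exactly when the action is cocompact. If $\hd(\Gamma)$ is finite, subgroups of finite index have the same homological dimension. For a torsion-free polycyclic group, $\hd$ is the Hirsch length.

\subsection{Irreducible subgroups}

\begin{defn}
A discrete subgroup $\Gamma<G$ is \emph{irreducible} if it is Zariski dense and $p_J(\Gamma)$ is dense in $G_J$ for every $J\subsetneq I$.
\end{defn}

\begin{lem}\label{l:proj}
If a Zariski dense discrete subgroup $\Gamma$ is not irreducible, then $p_J(\Gamma)$ is discrete for some $\emptyset\neq J\subsetneq I$.
\end{lem}

\begin{proof}
Choose $J_0\subsetneq I$ with $p_{J_0}(\Gamma)$ not dense. By Zariski density, the Lie algebra of its closure is an ideal. So the identity component of the closure is $G_{J_1}$ with $J_1\subsetneq J_0$, and $J=J_0\setminus J_1$ works.
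\end{proof}

\subsection{Cuts}

Let $\Gamma<G$ be discrete and torsion-free. Then $N=\Gamma\backslash X$ is a complete, orientable, aspherical manifold.

\begin{defn}
A \emph{cut} of $N$ is a decomposition $N=E_0\cup E_1$ into two closed, noncompact submanifolds of codimension zero, which meet along their common compact boundary $S$. We call $E_0$ and $E_1$ its \emph{sides}.
\end{defn}

Each side has finitely many components, so it contains a proper ray. A proper line which joins two such rays has odd intersection number with $S$. Hence $[S]\neq0$ in $H_{d-1}(N;\bZ/2)$, and $\hd(\Gamma)\geq d-1$. There is a converse, if one allows covers.

\begin{lem}\label{l:cut}
Suppose that $N$ is not compact and $\hd(\Gamma)\geq d-1$. Then there are a subgroup $\Lambda<\Gamma$ and a $\Lambda$-invariant open set $W\subset X$, disjoint from some $\Gamma$-orbit, such that $\Lambda\backslash\overline W$ is a side of a cut of $\Lambda\backslash X$.
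\end{lem}

\begin{proof}
We have $\hd(\Gamma)=d-1$. By Poincar\'e duality, $H^1_c(N;V)\neq0$ for some module $V$. Represent a nonzero class by a singular cocycle $c$ which vanishes on all paths in the complement of a nonempty compact submanifold $C$ of codimension zero. After enlarging $C$, no component of $N\setminus C$ is relatively compact. Let $\widetilde C\subset X$ be the preimage of $C$.

The lift of $c$ to $X$ is the coboundary of a function $F:X\to V$. This function is constant on each component of $X\setminus\widetilde C$, and $F(\gamma x)-\gamma F(x)$ does not depend on $x$. If $X\setminus\widetilde C$ were connected, we could take $F=0$ there. Then $F$ would be equivariant and supported in $\widetilde C$, and the class of $c$ would vanish.

So $X\setminus\widetilde C$ has two distinct components $W$ and $W'$. Let $\Lambda$ be the stabilizer of $W$ in $\Gamma$. Then $\Lambda\backslash\overline W$ is the closure of a component of $N\setminus C$, so it is noncompact with compact boundary. The other side $\Lambda\backslash(X\setminus W)$ is noncompact too, since the image of $W'$ in $N$ is not relatively compact.
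\end{proof}

\subsection{Sides of finite volume}

For nontrivial $\gamma,\gamma'\in\Gamma$, write $\gamma\sim\gamma'$ if a nontrivial power of $\gamma$ commutes with a nontrivial power of $\gamma'$. When this relation is transitive, $\Gamma$ permutes its classes by conjugation. In that case a subgroup which has a nontrivial abelian normal subgroup stabilizes a class.

\begin{lem}\label{l:thin}
Suppose that $\sim$ is transitive and that $N$ has a cut with a side of finite volume. Then the stabilizer of some class has homological dimension at least $d-1$.
\end{lem}

\begin{proof}
By the Margulis lemma \cite{BGS}, there is $\varepsilon>0$ such that, for all $x\in X$, the group $\Gamma_x$ generated by the elements which move $x$ by less than $\varepsilon$ is virtually nilpotent. Call $x$ \emph{thin} if $\Gamma_x\neq1$. All the nontrivial elements of $\Gamma_x$ then lie in one class $c(x)$, since they are related to a nontrivial central element of a nilpotent subgroup of finite index. The map $x\mapsto c(x)$ is equivariant and locally constant on the thin part.

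Let $E_1$ be the side of finite volume. It cannot contain infinitely many disjoint embedded balls of radius $\varepsilon/2$, so it is thin outside a compact set. Intersecting $E_1$ with a high regular level of a proper smooth function $N\to[0,\infty)$, we get a new cut whose hypersurface lies in the thin part. Some component $S_0$ of this hypersurface is nonzero in $H_{d-1}(N;\bZ/2)$.

The image of $\pi_1(S_0)$ in $\Gamma$ preserves a connected subset of the thin part of $X$. It thus lies in the stabilizer $\Sigma$ of a class. So $S_0$ lifts to $\Sigma\backslash X$, and $H_{d-1}(\Sigma;\bZ/2)\neq0$.
\end{proof}

\section{The ends of an irreducible quotient}\label{s:ends}

This section is devoted to the following result.

\begin{theorem}\label{ends}
Let $\Gamma<G$ be a torsion-free irreducible discrete subgroup. Then every cut of $N=\Gamma\backslash X$ has a side of finite volume.
\end{theorem}

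Fix a cut, and a smooth function $f$ which, outside a compact set, equals $0$ on $E_0$ and $1$ on $E_1$. It is enough to find a constant $\kappa$ with
\begin{equation}\label{goal}
f-\kappa\in L^2(N).
\end{equation}
Indeed $\kappa$ differs from one of $0$ and $1$, and the corresponding side then has finite volume.

If $G$ is simple, this is the known argument with property (T), compare \cite{Wr}. Let $F$ be the lift of $f$ to $\Gamma\backslash G$. Then $g\mapsto g\cdot F-F$ is a continuous cocycle with values in $L^2(\Gamma\backslash G)$. It is a coboundary by the Delorme--Guichardet theorem \cite{BHV}. So $F$ differs from a $G$-invariant function by an element of $L^2$, which is \eqref{goal}.

From now on we write $G=G_1\times G_2$ and $X=X_1\times X_2$, where the two factors are nontrivial but need not be simple. Both projections of $\Gamma$ are dense. Let $\Delta\geq0$ be the Laplacian, and put
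\[
\mathcal E=\{u\in C^\infty(N)\ :\ du\text{ has compact support}\}.
\]
There are three steps.
\begin{itemize}
\item \textbf{Step A.} For $u\in\mathcal E$, the $L^2$ norm of $\Delta u$ controls the mixed second derivatives of $u$.
\item \textbf{Step B.} By irreducibility, it also controls $du$ on each compact set.
\item \textbf{Step C.} This estimate gives \eqref{goal} by duality.
\end{itemize}

\subsection{Step A: the mixed derivatives}

Since $\Gamma$ preserves the product structure, we have on $N$ the decompositions $d=d_1+d_2$ of the exterior derivative and $\Delta=\Delta_1+\Delta_2$, with $\Delta_i=d_i^*d_i$. The operators $d_1$ and $d_2$ anticommute, and $d_2^*d_2$ commutes with $d_1$. For $u\in\mathcal E$ all the forms below have compact support, so
\[
\|d_2d_1u\|^2=\langle d_2^*d_2d_1u,d_1u\rangle=\langle d_1\Delta_2u,d_1u\rangle=\langle\Delta_2u,\Delta_1u\rangle .
\]
As $4ab\leq(a+b)^2$, we obtain
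\begin{equation}\label{bochner}
\|d_1d_2u\|_{L^2(N)}=\|d_2d_1u\|_{L^2(N)}\leq\tfrac12\|\Delta u\|_{L^2(N)}.
\end{equation}

\subsection{Step B: the local estimate}

\begin{prop}\label{p:local}
For every compact set $C\subset N$ there is a constant $c$ such that
\[
\|du\|_{L^2(C)}\leq c\,\|\Delta u\|_{L^2(N)}\qquad\text{for all }u\in\mathcal E.
\]
\end{prop}

\begin{proof}
We identify functions on $N$ with $\Gamma$-invariant functions on $X$. Choose open balls $D_i\subset X_i$ such that the image of $D=D_1\times D_2$ contains $C$. If the estimate fails, there are $u_n\in\mathcal E$ with
\[
\|du_n\|_{L^2(D)}=1,\qquad \int_Du_n=0,\qquad \|\Delta u_n\|_{L^2(N)}\to0 .
\]
A bounded subset of $X$ maps to $N$ with bounded multiplicity. So, by \eqref{bochner}, both $\Delta u_n$ and $d_2d_1u_n$ tend to $0$ in $\Lloc(X)$.

Define a 1-form on $X_1$ by averaging over $D_2$:
\[
\alpha_n(x_1)=\frac1{\operatorname{vol}D_2}\int_{D_2}d_1u_n(x_1,x_2)\,dx_2\ \in T^*_{x_1}X_1 .
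\]
The sequence $(\alpha_n)$ is bounded in $L^2(D_1)$. Let $B_i\supset D_i$ be balls. For each $x_1$, apply the Poincar\'e inequality on $B_2$ to the vector valued function $d_1u_n(x_1,\cdot)$, and then integrate over $x_1\in B_1$. This gives
\[
\|d_1u_n-\alpha_n\|_{L^2(B_1\times B_2)}\leq c(B_2,D_2)\,\|d_2d_1u_n\|_{L^2(B_1\times B_2)},
\]
where $\alpha_n$ is pulled back to $X$. Hence
\begin{equation}\label{split}
d_1u_n-\alpha_n\to0\quad\text{in }\Lloc(X).
\end{equation}
Now $d_1u_n$ is $\Gamma$-invariant. So for each fixed $\gamma=(\gamma_1,\gamma_2)\in\Gamma$,
\begin{equation}\label{almost}
\gamma_1^*\alpha_n-\alpha_n\to0\quad\text{in }\Lloc(X_1).
\end{equation}

We use the density of the first projection twice. First, \eqref{almost} shows that $(\alpha_n)$ is bounded in $L^2(\gamma_1D_1)$, and the open sets $\gamma_1D_1$ cover $X_1$. So $(\alpha_n)$ is bounded in $\Lloc(X_1)$. Second, any weak limit $\alpha$ of a subsequence is invariant under all the $\gamma_1$, hence under $G_1$. It equals its convolution with a smooth probability density of compact support on $G_1$, so it is smooth. It is then zero, because the stabilizer of a point of $X_1$ fixes no nonzero covector. Thus $\alpha_n\to0$ weakly in $\Lloc(X_1)$.

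By \eqref{split}, and the same argument in the second factor, $du_n$ is bounded in $\Lloc(X)$ and tends weakly to $0$. As $u_n$ has mean zero on $D$, the Poincar\'e inequality and Rellich's theorem give $u_n\to0$ strongly in $\Lloc(X)$. Take $\chi\in C_c^\infty(X)$ equal to $1$ on $D$. Then
\[
1\leq\int_X\chi^2|du_n|^2=\int_X\chi^2u_n\,\Delta u_n-2\int_X\chi u_n\,\langle d\chi,du_n\rangle\longrightarrow0,
\]
a contradiction.
\end{proof}

\subsection{Step C: duality}

Apply Proposition \ref{p:local} to the support of $df$. For every $h\in C_c^\infty(N)$ we get
\[
\Big|\int_Nf\,\Delta h\Big|=|\langle df,dh\rangle|\leq c\,\|df\|_{L^2(N)}\,\|\Delta h\|_{L^2(N)} .
\]
By the Riesz representation theorem, there is $w\in L^2(N)$ with $\int w\,\Delta h=\int f\,\Delta h$ for all $h$. In other words $\Delta w=\Delta f$ as distributions, and in particular $\Delta w\in L^2(N)$.

The Laplacian of a complete manifold is essentially self-adjoint on $C^\infty_c$ \cite{St}. So there are $w_n\in C_c^\infty(N)$ with $w_n\to w$ and $\Delta w_n\to\Delta f$ in $L^2(N)$. The functions $f-w_n$ belong to $\mathcal E$, and their Laplacians tend to $0$ in $L^2(N)$. By Proposition \ref{p:local} again, $d(f-w_n)\to0$ in $\Lloc(N)$. Therefore $f-w$ is constant. This proves \eqref{goal} and Theorem \ref{ends}. \qed

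\section{Groups without $\bZ^2$}\label{s:main}

\begin{theorem}\label{main}
Let $\Gamma<G$ be a torsion-free discrete subgroup which does not contain $\bZ^2$. Then $\hd(\Gamma)\leq d-2$.
\end{theorem}

The bound is attained by the cocompact lattices of $\bH^{d-2}$, acting on $\bH^{d-2}\times\bH^2$. The group $\Gamma$ is not assumed to be finitely generated or Zariski dense, so we first have to reach the situation of Theorem \ref{ends}.

\subsection{The Zariski closure}

\begin{prop}\label{p:closure}
Let $\Lambda<G$ be discrete and torsion-free, with $\hd(\Lambda)\geq d-1$ and without nontrivial abelian normal subgroups. Let $H$ be the identity component, as a Lie group, of its Zariski closure, and let $L$ be a Levi subgroup of $H$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $\Lambda$ is Zariski dense.
\item[(b)] Some orbit $Y$ of $L$ is a totally geodesic hypersurface of $X$. It is a symmetric space of noncompact type with the same rank as $X$, and $\Lambda\cap H$ admits a free, proper and cocompact isometric action on $Y$.
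\end{enumerate}
\end{prop}

\begin{proof}
Let $R$ be the solvable radical of $H$. The group $\Lambda\cap R$ is solvable and normal in $\Lambda$, so it is trivial. Hence $\Lambda_0=\Lambda\cap H$, which has finite index in $\Lambda$, embeds in $H/R$. By Auslander's theorem \cite[Theorem 8.24]{Ra}, the closure of the image of a discrete subgroup in $H/R$ has a solvable identity component. By Zariski density its Lie algebra is an ideal, so it is zero. Thus $\Lambda_0$ is discrete in $H/R$, which is a quotient of $L$ by a finite central subgroup.

By the Karpelevich--Mostow theorem \cite{Mo}, the Lie algebra of $L$ is stable under a Cartan involution of $\mathfrak g$. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ for the Cartan decomposition and $o\in X$ for the corresponding point. The orbit $Y=L\cdot o$ is totally geodesic and is the symmetric space of $L$. The group $H/R$ acts properly on $Y$, so $\Lambda_0$ acts freely and properly, and $\dim Y\geq d-1$.

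If $\dim Y=d$, the Lie algebra of $L$ contains $\mathfrak p+[\mathfrak p,\mathfrak p]=\mathfrak g$, and (a) holds. If $\dim Y=d-1$, the action on $Y$ is cocompact. Let $\nu\in\mathfrak p$ be normal to $Y$, and let $\mathfrak a\subset\mathfrak p$ be a maximal abelian subspace containing $\nu$. By Kostant's convexity theorem \cite{Ko}, the orthogonal projection of $\mathrm{Ad}(K)\nu$ to $\mathfrak a$ is the convex hull of the Weyl orbit of $\nu$, and so contains $0$. Therefore $\nu^\perp=T_oY$ contains a conjugate of $\mathfrak a$, and (b) holds.
\end{proof}

\subsection{Stabilizers of classes}

\begin{lem}\label{l:cyclic}
Let $\Gamma$ be as in Theorem \ref{main}. Then $\sim$ is transitive, and the stabilizer of each class has homological dimension at most one.
\end{lem}

\begin{proof}
As there is no $\bZ^2$, we have $\gamma\sim\gamma'$ exactly when $\langle\gamma\rangle\cap\langle\gamma'\rangle\neq1$. This relation is transitive. The Zariski identity component $Z$ of the Zariski closure of $\langle\gamma\rangle$ depends only on the class of $\gamma$, so it is normalized by the stabilizer $\Sigma$ of that class.

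The group $A=\Sigma\cap Z$ is a nontrivial discrete subgroup of an abelian Lie group with finitely many components. It is thus finitely generated, hence infinite cyclic. If $t\in\Sigma$, then $t^2$ centralizes $A$, so a positive power of $t$ lies in $A$. Hence $\Sigma/A$ is a torsion group. It is linear, since it embeds in the quotient of the normalizer of $Z$ by $Z$, so it is locally finite by Schur's theorem. Every finitely generated subgroup of $\Sigma$ is then torsion-free and virtually cyclic, hence cyclic. Homology commutes with directed unions, so $\hd(\Sigma)\leq1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Suppose that $\hd(\Gamma)\geq d-1$. A cocompact lattice of a symmetric space of rank $r$ contains $\bZ^r$ \cite{PR}, so $\Gamma$ is not cocompact. Lemma \ref{l:cut} gives $\Lambda<\Gamma$ such that $\Lambda\backslash X$ has a cut. In particular $\hd(\Lambda)\geq d-1\geq3$. By Lemma \ref{l:cyclic}, $\Lambda$ has no nontrivial abelian normal subgroup. Case (b) of Proposition \ref{p:closure} would give a $\bZ^2$, so $\Lambda$ is Zariski dense.

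We claim that $\Lambda$ is irreducible. Observe first that
\begin{equation}\label{kernel}
\text{if $J\subsetneq I$ and $p_J(\Lambda)$ is discrete, then }\Lambda\cap G_{I\setminus J}\neq1,
\end{equation}
for otherwise $\hd(\Lambda)\leq\dim X_J\leq d-2$. If the claim fails, Lemma \ref{l:proj} gives such a $J\neq\emptyset$. Put $Q=\Lambda\cap G_{I\setminus J}$, and let $J'$ be the set of indices $i$ with $p_i(Q)\neq1$. Then $\emptyset\neq J'\subsetneq I$. For $i\in J'$, the group $p_i(Q)$ is normal in a Zariski dense subgroup of $G_i$, so it is Zariski dense. Hence $Q$ has trivial centralizer in $G_{J'}$.

The identity component of the closure of $p_{J'}(\Lambda)$ normalizes the discrete group $Q$, so it centralizes $Q$ and is trivial. By \eqref{kernel}, $\Lambda$ meets $G_{I\setminus J'}$ nontrivially. It also meets $G_{J'}$ nontrivially, so it contains $\bZ^2$. This contradiction proves the claim.

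By Theorem \ref{ends}, the cut of $\Lambda\backslash X$ has a side of finite volume. By Lemma \ref{l:thin}, the stabilizer of some class has homological dimension at least $3$. This contradicts Lemma \ref{l:cyclic}. \qed

\subsection{Hyperbolic groups}

\begin{cor}\label{c:hyp}
If a word hyperbolic group $\Gamma$ acts properly by isometries on $X$, then $\dim\partial\Gamma\leq d-3$. In particular, for $p,q\geq2$, the fundamental group of a closed negatively curved manifold of dimension $p+q-1$ does not act properly by isometries on $\bH^p\times\bH^q$.
\end{cor}

\begin{proof}
The kernel of the action is finite, and $G$ has finite index in the isometry group of $X$. By Selberg's lemma we may assume, without changing the boundary, that $\Gamma$ is a torsion-free discrete subgroup of $G$. It has a finite classifying space, so its homological and cohomological dimensions agree \cite{Bi}. They equal $\dim\partial\Gamma+1$ by Bestvina and Mess \cite{BeM}. Since $\Gamma$ contains no $\bZ^2$, Theorem \ref{main} applies.
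\end{proof}

\section{Products of hyperbolic planes and 3-spaces}\label{s:psl}

In this section each of the $k\geq2$ simple factors of $G$ is $\PSL(2,\mathbb K_i)$, with $\mathbb K_i=\bR$ or $\bC$. We now allow $\Gamma$ to contain $\bZ^2$.

\begin{theorem}\label{lattice}
A torsion-free irreducible discrete subgroup $\Gamma<G$ with $\hd(\Gamma)\geq d-1$ is a lattice.
\end{theorem}

\subsection{Finding a cusp}

Let $B<G$ be the group of the maps $(z_i)\mapsto(t_iz_i+b_i)$. Its subgroup of translations $U=\prod\mathbb K_i$ has dimension $d-k$.

\begin{prop}\label{p:cusp}
Let $\Gamma<G$ be discrete, torsion-free and not cocompact, with $\hd(\Gamma)\geq d-1$. Suppose that $\Gamma$ projects injectively to each simple factor, and densely to each complex factor. Then, up to conjugacy, $\Gamma$ has a subgroup $\Sigma<B$ such that $\Sigma\cap U$ is a lattice in $U$ and $\Sigma/(\Sigma\cap U)$ is finitely generated abelian of rank $k-1$.
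\end{prop}

\begin{proof}
The group $\Gamma$ embeds in $\PSL(2,\bC)$. There, all the nontrivial powers of an element of infinite order have the same centralizer, which is abelian and has a solvable normalizer. So $\sim$ is transitive and the stabilizers of its classes are solvable.

We first show that $\Gamma$ has a solvable subgroup $\Sigma$ with $\hd(\Sigma)\geq d-1$. Take $\Lambda$ and $W$ as in Lemma \ref{l:cut}. If $\Lambda$ has a nontrivial abelian normal subgroup, it stabilizes a class and we take $\Sigma=\Lambda$. Otherwise we apply Proposition \ref{p:closure}.

In case (a), the projections of $\Lambda$ are injective and $\hd(\Lambda)>d-2$, so $\Lambda$ is irreducible by Lemma \ref{l:proj}. Then Theorem \ref{ends} and Lemma \ref{l:thin} give $\Sigma$.

Case (b) does not occur. Indeed, let $\nu$ be normal to $Y$, number the factors so that its component $\nu_1$ in the first one is nonzero, and write $\nu=\nu_1+\nu'$ and $X=X_1\times X'$. Choose $e\neq0$ tangent to $X_1$ and orthogonal to $\nu_1$. Both $e$ and $v=|\nu'|^2\nu_1-|\nu_1|^2\nu'$ are tangent to $Y$. As $Y$ is totally geodesic, the curvature tensor satisfies
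\[
0=\langle R(v,e)e,\nu\rangle=|\nu'|^2\,\langle R(\nu_1,e)e,\nu_1\rangle ,
\]
so $\nu'=0$ and $Y=Y_1\times X'$. Since $Y$ has no Euclidean factor, $Y_1$ is a plane in $X_1=\bH^3$. So $L=\PSL(2,\bR)\times\prod_{i\geq2}G_i$. This is a maximal connected subgroup of $G$, hence $H=L$, and $\Lambda\cap H$ preserves $Y\subset X$ and is cocompact on it. Now $\overline W$ is noncompact modulo $\Lambda\cap H$, while its boundary is compact. So $\partial W$ lies within some distance $\rho$ of $Y$, and $W$ contains a component of $\{x:\operatorname{dist}(x,Y)>\rho\}$. This component is $O\times X'$ with $O$ open in $\bH^3$. By the density hypothesis it meets every $\Gamma$-orbit, contrary to the choice of $W$.

We now describe $\Sigma$. After passing to finite index and conjugating, each of its projections is upper triangular or, in a real factor, a group of rotations. In the second case $\Sigma$ would act properly on the product of the other factors, which has dimension $d-2$. So $\Sigma<B$. If $\Sigma\cap U=1$, then $\Sigma$ is abelian, and each projection lies in a torus or in $\mathbb K_i$. Being discrete, $\Sigma$ would have rank at most $d-k\leq d-2$. So there is a nonzero $b\in\Sigma\cap U$, and all its coordinates are nonzero by injectivity.

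Let $T=\Sigma/(\Sigma\cap U)\subset\prod\mathbb K_i^*$. The orbit $T\cdot b$ lies in the discrete group $\Sigma\cap U$. So $T$ is discrete, and it has no element with $|t_i|<1$ for all $i$. Hence $T$ is finitely generated of rank at most $k-1$. Thus $\Sigma$ is polycyclic, and
\[
d-1\leq\hd(\Sigma)=\operatorname{rank}(\Sigma\cap U)+\operatorname{rank}T\leq(d-k)+(k-1).
\]
Both ranks are therefore maximal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
We may assume that $\Gamma$ is not cocompact. For $J\subsetneq I$, the discrete group $\Gamma\cap G_J$ is normalized by a dense subgroup of $G_J$, so it is trivial. Hence Proposition \ref{p:cusp} applies, and $\Gamma$ contains a lattice of $U$ which meets every proper normal subgroup of $G$ trivially. A theorem of Benoist and Miquel \cite{BM}, which goes back to Selberg for products of $\PSL(2,\bR)$, states that in real rank at least two a Zariski dense discrete subgroup containing such a lattice of a horospherical subgroup is an arithmetic lattice of $G$.
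\end{proof}

For example, let $\mathcal O$ be the ring of integers of a real quadratic field. By Lemma \ref{l:proj} and Theorem \ref{lattice}, a torsion-free subgroup of infinite index in $\PSL(2,\mathcal O)$ which is Zariski dense in $\PSL(2,\bR)\times\PSL(2,\bR)$ has homological dimension at most two.

\subsection{Which 3-manifold groups act on $\bH^2\times\bH^2$?}

\begin{cor}
Let $M$ be a closed aspherical 3-manifold. A subgroup of finite index of $\pi_1(M)$ acts properly by isometries on $\bH^2\times\bH^2$ if and only if $\pi_1(M)$ is virtually one of the following:
\begin{itemize}
\item $\pi_1(S)\times\bZ$, with $S$ a closed hyperbolic surface;
\item $\bZ^2\rtimes_A\bZ$, with $A\in\mathrm{SL}(2,\bZ)$ of trace greater than $2$.
\end{itemize}
\end{cor}

\begin{proof}
The first groups act factor by factor, and the second ones embed discretely in $B$ by diagonalizing $A$. Conversely, passing to a finite cover, assume that $\Gamma=\pi_1(M)$ is a discrete subgroup of $G=G_1\times G_2$, with $G_i=\PSL(2,\bR)$. It is torsion-free and $\hd(\Gamma)=3$. Put $Q_i=\Gamma\cap G_i$.

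If $Q_1=Q_2=1$, Proposition \ref{p:cusp} gives $\Sigma=\bZ^2\rtimes\bZ$, where the generator acts on a lattice of $\bR^2$ by a nontrivial positive diagonal matrix. As $\hd(\Sigma)=3$, the corresponding cover of $M$ is compact, and we are in the second case.

If some $Q_i$ is infinite cyclic, then $p_i(\Gamma)$ normalizes it, and so lies virtually in the one-parameter subgroup containing it. A subgroup of finite index of $\Gamma$ then acts properly, hence cocompactly, on $\bH^2\times\bR$. We are in the first case by \cite{Sc2}.

Otherwise we may assume that $Q_1$ is a non-elementary Fuchsian group. Its normalizer in $G_1$ is discrete, so $p_1(\Gamma)$ is discrete. As $\hd(\Gamma)>2$, the kernel $Q_2$ is nontrivial, hence non-elementary too. So $\Gamma$ contains $F_2\times F_2$, which has finitely generated subgroups that are not finitely presented. This is impossible in a 3-manifold group \cite{Sc1}.
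\end{proof}

\begin{thebibliography}{99}

\bibitem{BDGG} U. Bader, A. Dogon, M. Glasner and Y. Gorfine, \emph{On the strong spectral gap conjecture}, arXiv:2612.46985.

\bibitem{BGL} U. Bader, T. Gelander and A. Levit, \emph{Spectral gap for products and a strong normal subgroup theorem}, arXiv:2411.07033.

\bibitem{BGS} W. Ballmann, M. Gromov and V. Schroeder, \emph{Manifolds of nonpositive curvature}, Birkh\"auser, 1985.

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem{BM} Y. Benoist and S. Miquel, \emph{Arithmeticity of discrete subgroups containing horospherical lattices}, Duke Math. J. 169 (2020).

\bibitem{BeM} M. Bestvina and G. Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991).

\bibitem{Bi} R. Bieri, \emph{Homological dimension of discrete groups}, Queen Mary College Mathematics Notes, 1976.

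\bibitem{BF} N. Brady and B. Farb, \emph{Filling-invariants at infinity for manifolds of nonpositive curvature}, Trans. Amer. Math. Soc. 350 (1998).

\bibitem{BFMvL} N. Brody, D. Fisher, M. Mj and W. van Limbeek, \emph{Greenberg--Shalom's commensurator hypothesis and applications}, arXiv:2308.07785.

\bibitem{CMW} C. Connell, D. B. McReynolds and S. Wang, \emph{Homological dimension of discrete subgroups in higher rank simple Lie groups}, arXiv:2504.18923.

\bibitem{Ko} B. Kostant, \emph{On convexity, the Weyl group and the Iwasawa decomposition}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973).

\bibitem{MS} Y. Matsushima and G. Shimura, \emph{On the cohomology groups attached to certain vector valued differential forms on the product of the upper half planes}, Ann. of Math. 78 (1963).

\bibitem{Mo} G. D. Mostow, \emph{Some new decomposition theorems for semi-simple groups}, Mem. Amer. Math. Soc. 14 (1955).

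\bibitem{NR} T. Napier and M. Ramachandran, \emph{Structure theorems for complete K\"ahler manifolds and applications to Lefschetz type theorems}, Geom. Funct. Anal. 5 (1995).

\bibitem{PR} G. Prasad and M. S. Raghunathan, \emph{Cartan subgroups and lattices in semi-simple groups}, Ann. of Math. 96 (1972).

\bibitem{Ra} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{Sc1} P. Scott, \emph{Finitely generated 3-manifold groups are finitely presented}, J. London Math. Soc. 6 (1973).

\bibitem{Sc2} P. Scott, \emph{The geometries of 3-manifolds}, Bull. London Math. Soc. 15 (1983).

\bibitem{Sh} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. 141 (2000).

\bibitem{St} R. Strichartz, \emph{Analysis of the Laplacian on the complete Riemannian manifold}, J. Funct. Anal. 52 (1983).

\bibitem{Wr} K. Wr\'obel, \emph{Infinite volume ends of quotient graphs and homogeneous spaces}, arXiv:2411.19776.

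\end{thebibliography}

\end{document}
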